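\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\oF}{\overline F}
\newcommand{\oO}{\overline O}
\newcommand{\oR}{\overline R}
\newcommand{\oS}{\overline S}
\newcommand{\oV}{\overline V}
\newcommand{\oX}{\overline X}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
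\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\title{Compact moduli of K3 surfaces in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the universal polarized K3 surface of degree $2d$ to a family of semi log canonical surfaces over a toroidal compactification of the integral moduli space, at every prime $p\nmid 2d$. For $p>5$ we deduce that the stable pair compactification for the rational curve divisor is proper over $\bZ_{(p)}$. Up to finite maps, its boundary strata in characteristic $p$ are the reductions of those of the complex semitoroidal compactification.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,L)$ be a K3 surface with a primitive polarization of degree $2d$. Over $\bC$, the moduli space $F_{2d}$ of such surfaces is an arithmetic quotient, so it has toroidal and semitoroidal compactifications. A canonical choice of a divisor $R\in|nL|$ gives a compactification of another kind, by KSBA stable pairs $(X,\epsilon R)$. Alexeev and Engel \cite{AE} proved that its normalization is semitoroidal when $R$ is \emph{recognizable}, and that the sum of the rational curves in $|L|$ is recognizable. Alexeev, Engel and Han \cite{AEH} did the same for a curve of genus $g\ge2$ fixed by a nonsymplectic automorphism. Both proofs rest on the Kulikov--Persson--Pinkham theorem and on complex periods.

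The compactified moduli of curves \cite{DM} and of abelian varieties \cite{FC,Ale} are defined over the integers. For K3 surfaces, the Kuga--Satake construction maps the moduli stack to an integral model $S$ of a Shimura variety, and Madapusi Pera \cite{MP19} constructed toroidal compactifications $\oS$ of $S$. But that construction puts semiabelian varieties on the boundary, and no surfaces.

The usual way to find the missing surfaces is semistable reduction. For K3 surfaces in residue characteristic $p$, Maulik \cite{Mau} and Matsumoto \cite{Mat} obtain it when $p$ is large compared with $d$. In general it is taken as a hypothesis, both for K3 surfaces \cite{LM} and for the properness of moduli of stable surfaces \cite{ABP}. The case of finite monodromy was settled for $p\nmid 2d$ by Bragg--Yang \cite{BY} and D'Addezio--van Hoften \cite{DvH}. For Weierstrass elliptic K3 surfaces, Odaka notes that a compactification can be built over $\bZ[1/6]$ from the equations \cite[Sec.~4]{Oda}.

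We prove the K3 analogue of the theorem of Faltings and Chai, in all degrees. Write $\oS_e$ for the smooth proper stack obtained from $\oS$ by taking the $e$th root of each boundary divisor.

\begin{theorem}\label{thm:main}
Fix $d$ and a neat level. There are a fan and an integer $e$ with the following property. For every prime $p$ dividing neither $2d$ nor the level, the stack $\oS_e$ over $\bZ_{(p)}$ carries a flat projective family of surfaces, with a relatively ample effective Cartier divisor $\cR$, such that:
\begin{enumerate}
\item Over $S$ it is the universal K3 surface with $ADE$ singularities.
\item Over $\bC$ it is the Alexeev--Engel family for the rational curve divisor.
\item Every geometric fiber $(X,R)$ over the boundary, in either characteristic, is a stable pair: $X$ is Gorenstein, $\omega_X\simeq\cO_X$, and $(X,\epsilon R)$ is semi log canonical for $0<\epsilon\ll1$.
\item $\cR$ is flat over $\oS_e$ outside a closed subset $\Theta$ of the supersingular locus.
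\end{enumerate}
\end{theorem}

Spreading out from $\bC$ gives such a statement away from an unspecified finite set of primes. The content of the theorem is that no good prime is lost, however small it is compared with $d$. In particular, every polarized K3 surface of degree $2d$ over a discretely valued field of residue characteristic $p\nmid2d$ has potentially slc reduction (Corollary~\ref{cor:reduction}).

For $p>5$ the stack of stable pairs is separated. Theorem~\ref{thm:moduli} then says that the Alexeev--Engel compactification extends to a proper stack over $\bZ_{(p)}$, whose boundary is governed by the same semifan in both characteristics. We do not treat the primes dividing $2d$, and we do not decide whether $\Theta$ is empty.

\smallskip

The proof does not start from a surface over a $p$-adic field. It starts from a complex Kulikov surface whose periods are $p$-adically integral. We reduce it modulo $p$, and then smooth it over a two-dimensional base $\Spec O[[t]]$. These bases pass through all closed points of the boundary of $\oS$ in characteristic $p$. On each of them we show that the rational curve divisor stays away from the strata modulo $p$. A Hartogs-type lemma then extends the family from the two-dimensional base to a neighborhood of it.

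Several ingredients are adapted from earlier work. The smoothing uses the deformation theory of Friedman \cite{Fri} and Kawamata--Namikawa \cite{KN}, developed in mixed characteristic by Nakkajima \cite{Nak}. The reduction of the components follows Gross--Hacking--Keel \cite{GHK}. The idea that limits of rational curves are rigid because they come from trees is from \cite[Sec.~10]{AE}. We need a form of it that allows inseparable families and $p$-adic degeneration.

\smallskip

Section~\ref{sec:moduli} recalls the integral moduli space and the complex theory. In Section~\ref{sec:kulikov} we build the two-dimensional families, and in Section~\ref{sec:rc} we study the rational curve divisor on them. Section~\ref{sec:slc} contains the proof of the main theorem. Section~\ref{sec:ext} applies it to stable reduction and to surfaces with automorphisms.

\section{Moduli of K3s in mixed characteristic}\label{sec:moduli}

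\subsection{Notations}

Fix a prime $p\nmid 2d$. Put $k=\overline{\mathbb F}_p$ and $W=W(k)$. We identify an algebraic closure of $W[1/p]$ with $\bC$. So $\bC$ has a $p$-adic valuation $v\colon\bC^*\to\bQ$, with valuation ring $\oO$. A complex number is a \emph{unit} if its valuation is zero. The letter $O$ denotes the ring of integers of a finite extension $K\subset\bC$ of $W[1/p]$, which we enlarge when needed.

\begin{definition}
A \emph{stable pair} over an algebraically closed field is a connected projective Gorenstein surface $X$ with $\omega_X\simeq\cO_X$, together with an ample effective Cartier divisor $R$ such that $(X,\epsilon R)$ is slc for $0<\epsilon\ll1$.
\end{definition}

In any characteristic, the group $\Aut(X,R)$ of a stable pair is finite. Otherwise, being linear, it contains $\mathbb G_a$ or $\mathbb G_m$ acting nontrivially on some component. On a suitable equivariant resolution of that component, the general orbit closure is a fiber $F\simeq\bP^1$ of a ruling. The crepant boundary is invariant and has coefficients at most $1$, so it has degree at most $2$ on $F$. This contradicts the ampleness of $K_X+\epsilon R$.

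\begin{definition}
Let $\cP$ be the stack over $\bZ_{(p)}$ of flat projective families of surfaces $X$ with an ample relative effective Cartier divisor $R$, whose geometric fibers satisfy
\[
h^0(\cO_X)=1,\qquad H^i(X,\cO(mR))=0\ \text{ for } i,m>0,\qquad \Aut(X,R)\text{ is finite}.
\]
\end{definition}

These conditions are open. So $\cP$ is an algebraic stack, locally of finite type, with quasi-finite separated diagonal. The \emph{section algebra} $\cE=\bigoplus_{m\ge0}\pi_*\cO(mR)$ of a family in $\cP$ is flat and commutes with base change. The family is recovered from $\cE$ and the section $s\in\cE_1$ defining $R$.

\subsection{The integral period map}

Let $M$ be the stack over $\bZ_{(p)}$ of smooth K3 surfaces with a primitive nef class $L$ of square $2d$. Families are allowed to be algebraic spaces. The stack $M$ is smooth, and the locus where $L$ is ample is dense in both fibers.

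Let $S$ be the integral canonical model over $\bZ_{(p)}$ of the GSpin Shimura variety of the lattice $L^\perp\subset H^2(X,\bZ)$. We take a neat level, contained in the standard one and hyperspecial at $p$.

\begin{theorem}\label{thm:period}
There are a finite \'etale cover $M'\to M$ and an \'etale period morphism $M'\to S$. It is an open immersion on the ample locus, and it is surjective.
\end{theorem}

\begin{proof}
Everything but surjectivity is in \cite[Sec.~5]{MP15}, and surjectivity over $\bC$ is classical. Now consider a K3 surface over $K$ which has a line bundle of degree prime to $p$ and unramified $\ell$-adic $H^2$. Since $p>2$, it has potentially good reduction. This is \cite[Thm.~8.10]{BY}, whose hypothesis on Hecke orbits is proved in \cite{DvH}.

Lift $x\in S(k)$ to $S(W)$, and apply this result to the K3 surface at the generic point. After flops, $L$ is nef on the closed fiber \cite[Sec.~4]{LM}. It is primitive there, because its $\ell$-adic classes are primitive for $\ell\ne p$ and $p\nmid 2d$. We get a point of $M'(O)$. It maps to the chosen lift since $S$ is separated.
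\end{proof}

\subsection{Toroidal compactifications}\label{sec:toroidal}

A smooth projective admissible fan gives a smooth proper compactification $\oS$ of $S$ over $\bZ_{(p)}$, see \cite[Thm.~4.1.5]{MP19} and \cite[Sec.~8]{HMP}. After refining the fan, the boundary is a relative simple normal crossings divisor. Over $W$, its strata are of two kinds:
\begin{enumerate}
\item[(II)] torsors under abelian schemes over the integral models of open modular curves;
\item[(III)] torsors under split tori over $W$, whose closures are complete toric varieties.
\end{enumerate}
In particular, no boundary stratum contains a complete rational curve.

The primitive $\ell$-adic cohomology defines a local system on $S$, for $\ell\neq p$. Its monodromy around each boundary divisor is unipotent. For the divisors through a given point, the logarithms $N_1,\dots,N_r$ correspond to the rays of a cone of the fan. So they are linearly independent.

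\subsection{The rational curve divisor}\label{sec:rcdef}

From now on, $R\in|nL|$ is the sum of the rational curves in $|L|$ on the generic K3 surface of degree $2d$ in characteristic $0$.

\begin{theorem}[{\cite[Thms.~1 and 2]{AE}}]\label{thm:AE}
\leavevmode
\begin{enumerate}
\item $R$ is recognizable. That is, it extends to a flat family of divisors over $M_\bC$, and for a Kulikov surface $X_0$ its limit in a quasipolarized smoothing of $(X_0,L)$ is independent of the smoothing, up to $\Aut^0(X_0)$.
\item For a sufficiently fine fan, the map from $S_\bC$ to the coarse moduli space of stable pairs extends to $\oS_\bC$.
\end{enumerate}
\end{theorem}

Fix such a fan. The stack of complex stable pairs is separated and Deligne--Mumford. So by Abhyankar's lemma the map in (2) lifts to the stack after we take $e$th roots of the boundary divisors, for $e$ sufficiently divisible. Fix such an $e$. Neither choice depends on $p$. The resulting family over $\oS_{e,\bC}$ is unique, hence defined over $\bQ$. It lies in $\cP$ by the vanishing theorem of \cite{SB}.

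The closure of $R$ in the universal surface over $M$ is a Cartier divisor. Its section algebra is flat and commutes with base change, since nef and big line bundles on K3 surfaces have no higher cohomology. Its $\Proj$ is the family of $ADE$ models.

We thus have a graded algebra with a section on the union of $\oS_{e,\bQ}$ and the ample locus of $S$. The complement of this union has codimension at least $2$.

\begin{definition}\label{def:E}
Let $(\cE,s)$ be the degreewise reflexive extension of this algebra and its section to $\oS_e$. Let $\Theta\subset S$ be the zero locus of the section $s$ of $\cE_1|_S$.
\end{definition}

Reflexive extension commutes with flat pullback. So by Theorem~\ref{thm:period}, $\Proj\cE$ is the family of $ADE$ K3 surfaces over all of $S$.

\begin{lemma}\label{lem:theta}
The K3 surface at a geometric point of $\Theta$ has Picard rank $22$.
\end{lemma}

\begin{proof}
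By construction $s$ does not vanish along a divisor of $S$. So the rational section $[s]$ of the projective bundle of lines in $\cE_1$ is undefined at each $x\in\Theta$. By Zariski's main theorem, the closure of its graph has a fiber of positive dimension over $x$. Each point of this fiber is a limit of sums of rational curves. Hence the surface is dominated by a ruled surface, and its $H^2$ is spanned by divisor classes.
\end{proof}

So $(\cE,s)$ defines a morphism from $\oS_{e,\bQ}\cup(S\setminus\Theta)$ to $\cP$. It remains to understand $\cE$ along the boundary in characteristic $p$.

\section{Kulikov models over two-dimensional bases}\label{sec:kulikov}

\subsection{Complex Kulikov models}

We refer to \cite{FS} and \cite[Secs.~3--5]{AE} for the facts in this subsection. Let $X_0=\bigcup V_i$ be the central fiber of a Kulikov model $X\to(C,0)$ with simple normal crossings. Let $D_i\in|-K_{V_i}|$ be the double locus on $V_i$. The \emph{strata} of $X_0$ are its components, double curves and triple points.

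In Type II the dual complex is a segment, and the double curves are copies of an elliptic curve $E$. The two end components are rational and the others are ruled over $E$. In Type III the dual complex is a sphere, each $V_i$ is rational, and each $D_i$ is a cycle of rational curves. In both types the following holds.
\begin{equation}\label{eq:sat}
\parbox{0.85\textwidth}{The classes $\xi_i=\cO_X(V_i)|_{X_0}$ span a saturated sublattice of $\bigoplus\NS(V_i)$, and $\sum\xi_i=0$ generates the relations among them.}
\end{equation}

In Type III, orient the sphere. This orients each cycle $D_i$. On each component of $D_i$ choose a coordinate $z$ running from $0$ to $\infty$ between the two nodes. Do this so that the two coordinates on a double curve are inverse to each other. For a divisor $\Gamma$ on $V_i$ which avoids the nodes, set
\begin{equation}\label{eq:phi}
\phi_i(\Gamma)=\prod_{P\in D_i}z(P)^{(\Gamma\cdot D_i)_P}.
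\end{equation}
This defines a homomorphism $\phi_i\colon\Pic V_i\to\bC^*$. Let
\[
\partial\colon\textstyle\bigoplus\Pic V_i\to\bZ^{\{\text{double curves}\}}
\]
be the difference of the degrees on the two sides. Up to signs, the \emph{period} $\psi$ of $X_0$ is the restriction of $\phi=\prod\phi_i$ to $\ker\partial$.

We say that $X_0$ has \emph{integral periods} if $j(E)\in\oO$ in Type II, and if the values of $\psi$ are units in Type III.

The periods can be read off from the limit of the period map. In Type II, $j(E)$ is the $j$-invariant of its image in the modular curve. For each Type III stratum $T$, fix a lattice point $\lambda$ in the relative interior of its cone. The ray through $\lambda$ defines a boundary divisor $\Delta_\lambda\simeq(\bC^*)^{18}$, which surjects onto $T_\bC$. For degenerations with limit in $\Delta_\lambda$, each value $\psi(\alpha)$ is a function of the limit point, equal to a character times a constant. These characters span a subgroup of finite index. If the character is trivial, the constant is a root of unity.

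\begin{definition}\label{def:adm}
A complex point of a Type II stratum is \emph{admissible} if its $j$-invariant lies in $\oO$. A complex point of a Type III stratum is \emph{admissible} if it is the image of a point of $\Delta_\lambda$ at which all $\psi(\alpha)$ are units.
\end{definition}

So the admissible points of a Type III stratum form exactly one orbit under the group of $\oO$-points of its torus.

\begin{lemma}\label{lem:divmodel}
Let $y$ be admissible. There is a Kulikov model $X\to(C,0)$ with a line bundle $L$, and a lift of $C\setminus0$ to $M'$, such that:
\begin{enumerate}
\item The period map sends $0$ to $y$, its orders of contact with the boundary divisors are divisible by $e$, and $X_0$ has integral periods.
\item The closure of $R$ is nef and contains no stratum of $X_0$.
\item There is a line bundle $H$ which is nef and big on each $V_i$, and has degree $0$ only on $(-2)$-curves disjoint from $D_i$.
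\item Both $H$ and $L_R:=\cO_X(R)$ have the form $L^a(\sum a_iV_i)$ with $a>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a very general algebraic arc through $y$ in Type II, or through the point of $\Delta_\lambda$ in Type III. Its geometric generic fiber has Picard rank $1$. After a base change (1) holds, and the stable model $(\oX,\oR)$ has a projective semistable resolution. Run the minimal model program on it over $\oX$.

The result $X'$ is projective, terminal and $\bQ$-factorial. The pair $(X',X_0')$ is dlt and crepant over $(\oX,\oX_0)$. So $K_{X'}\sim0$, and the pullback of $\oR$ is nef and contains no stratum. The components of $X'_0$ are Cartier by \cite[Lem.~5.1]{Kaw}. The strata of a dlt pair are normal, so $X'$ and the components of $X'_0$ are smooth along the double curves. Away from these curves $X_0'$ has $ADE$ singularities.

The monodromy is unipotent, so it is trivial on their root lattices. Hence they admit a simultaneous resolution $X\to X'$. Let $H$ be the pullback of an ample line bundle. Part (4) holds because the generic Picard rank is $1$.
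\end{proof}

\subsection{Reduction modulo $p$}

Fix $y$ and $X$ as in Lemma~\ref{lem:divmodel}.

\begin{proposition}\label{prop:reduction}
The surface $X_0$ has a model $X_O$, glued from smooth projective models of the $V_i$ along relative normal crossings divisors. Its closed fiber $X_k$ is a Kulikov surface with the same dual complex. Moreover:
\begin{enumerate}
\item $\omega_{X_O/O}$ is trivial, $X_O$ is $d$-semistable over $O$, and all line bundles on $X_0$ extend uniquely to $X_O$.
\item On $X_k$, the bundle $H$ satisfies Lemma~\ref{lem:divmodel}(3), and $L_R$ is nef.
\item In Type III, the coordinates $z$ can be chosen to extend to coordinates over $O$, and so that all $\phi_i$ take unit values.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Type II.} The curve $E$ has a smooth model over $O$. Each pair $(V,D)=(V_i,D_i)$ is obtained from a minimal one by blowing up points of $D$ successively. A minimal pair is either a plane cubic, or $D\subset\bP(g_*\mathcal M)$. In the second case $\mathcal M$ is a line bundle on $D$, and $g$ is a double cover $E\to\bP^1$ or $E\sqcup E\to E$. Points, line bundles and isomorphisms of genus one curves extend to their smooth models. So the components and their gluing extend over $O$.

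\emph{Type III.} The homomorphism $v\circ\phi$ vanishes on $\ker\partial$. Rescaling the coordinates changes it by $u\circ\partial$, where $u$ is an arbitrary $\bQ$-valued homomorphism. So we may assume that $v\circ\phi=0$.

After some blowups of nodes, a pair $(V,D)$ is obtained from a toric pair $(\oV,\overline D)$ by successive blowups of smooth points of the boundary \cite{GHK}. At each blowup of a node, scale the coordinate on the new curve so that $\phi$ of its class is a unit. Then $\phi$ still takes unit values. The coordinate of each blown-up point of $\overline D$ is the value of $\phi$ on an exceptional class. So it is a unit.

On the component $\overline D_j$, write $z=c_jw_j$ with $w_j$ the toric coordinate. Then $\phi(\Gamma)=\pm\prod c_j^{\Gamma\cdot\overline D_j}$ for $\Gamma\in\Pic\oV$. The vectors $(\Gamma\cdot\overline D_j)_j$ are exactly the relations among the primitive vectors of the fan of $\oV$. Hence $v(c_j)$ is a linear function of the $j$th primitive vector. After translating by an element of the torus, all $c_j$ are therefore units.

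Now take the toric model of $\oV$ over $O$, blow up the closures of the given points, and contract the boundary curves that were added. We get a model of $(V,D)$ on which the $z$ are coordinates. These models glue. This proves (3).

\emph{Line bundles.} A line bundle on $X_0$ extends to each component. The valuations of the gluing maps form a $1$-cocycle on the dual complex. It is a coboundary, so the bundle extends to $X_O$.

Suppose that a line bundle on a connected union of strata of $X_O$ is trivial on the generic fiber. On each stratum, a trivializing section is a constant times a nowhere vanishing section. These constants have the same valuation where strata meet. So the bundle is trivial. This gives uniqueness. Applied to $\omega$ and to $\mathcal Ext^1(\Omega^1,\cO)$, it gives the rest of (1).

\emph{Positivity.} By adjunction, a curve of negative square on a component $V_k$ is a double curve, a $(-1)$-curve, or a $(-2)$-curve disjoint from $D$. The first two kinds lift to characteristic $0$. So $H$ is positive on them, and $L_R$ is nonnegative.

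Suppose that $H\cdot\Gamma<0$ for a curve $\Gamma$ of the third kind. We flop it, as in \cite[Sec.~4]{LM}. Its contraction has the local equation $x_1x_2=x_3^2-a^2$ with $0\ne a\in O$, and we take the other small resolution. This changes neither fiber of the model, nor a neighborhood of $D$. The new model is projective since $H^2(V_k,\cO)=0$. The class $H$ on $V_k$ is replaced by its reflection in $\Gamma$. Its degree against a fixed ample class drops and stays positive, so the process ends.

Then $H$ is nef on $V_k$ and $H^2>0$. The Hodge index theorem gives the claim about $H$. On curves disjoint from $D$, the degree of $L_R$ is a positive multiple of that of $H$. Since $L_R$ is effective on $V_k$, it is nef.
\end{proof}

\subsection{Smoothing}

Put $Z=\Spec O[[t]]$ and $Z^*=Z\setminus\{t=0\}$.

\begin{proposition}\label{prop:smoothing}
There is a proper flat algebraic space $\cX\to Z$ with a line bundle $L$, which restricts to $(X_O,L)$ over $t=0$. Along $X_k$ it has the formal equations $x_1=t$, $x_1x_2=t$ or $x_1x_2x_3=t$. Over $Z^*$ it is a family of smooth K3 surfaces on which $L$ is nef.
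\end{proposition}

\begin{proof}
By $d$-semistability, $X_O$ has a log structure which is log smooth over the standard log point over $O$, see \cite{KN,Ols}. Let $\Omega$ be the bundle of relative log $1$-forms. Its determinant is $\omega\simeq\cO$, so the log tangent bundle $\mathcal T$ is isomorphic to $\Omega$.

We first check that $H^0(X_k,\Omega)=0$, as in \cite{Nak}. A section restricts on $V_i$ to a form with log poles along $D_i$. Its residues are constants, and they form a $1$-cocycle on the dual complex. So the residue along a curve of $V_i\cap V_j$ is $a_j-a_i$, for some $a_i\in k$. The residue sequence and the unimodularity of $\NS(V_i)$ give $\sum a_j\xi_j=0$ in $\bigoplus\NS(V_i)\otimes k$. By \eqref{eq:sat} all $a_j$ are equal, so the form is regular on each $V_i$. It then vanishes on the rational components. On an elliptic ruled component it is determined by its restriction to one double curve, so it vanishes there too.

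By duality $H^2(X_k,\mathcal T)=0$. Hence $H^2(X_O,\mathcal T)=0$, and $H^1(X_O,\mathcal T)$ surjects onto $H^1(X_k,\mathcal T)$. So a log smooth deformation over $O[t]/t^m$ always extends to $O[t]/t^{m+1}$.

The obstruction to extending $L$ lies in $H^2(X_O,\cO)\simeq O$. Changing the extension by $\theta\in H^1(X_O,\mathcal T)$ changes the obstruction by $\theta\cup c_1(L)$. In $H^2(X_k,\omega)=k$ we have
\[
c_1(L)^2=\textstyle\sum_i(L|_{V_i})^2=2d\ne0 .
\]
So cup product with $c_1(L)$ is surjective, and we can extend $L$ at every step. The $\xi_i$ extend through the log structure. Hence so do $H$ and $L_R$.

Contract the $ADE$ configurations on $X_k$ on which $H$ is trivial. The formal deformation blows down to a deformation of the contracted surface, and $H$ descends to an ample line bundle. This deformation is algebraizable by Grothendieck's theorem. Its formal simultaneous resolution is algebraizable by Artin's theorem \cite{Art}. This gives $\cX$.

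Since $H^1(X_k,\cO)=0$ and $\omega_{X_k}$ is trivial, the same holds on all fibers. The bundle $H$ is relatively nef, and over $Z^*$ it is a positive power of $L$.
\end{proof}

\subsection{The period map}\label{sec:slice-period}

The complex log smoothings of $(X_0,L)$ form a smooth germ with a smooth discriminant \cite{Fri,KN}. Both $X$ and $\cX\otimes\bC[[t]]$ are arcs through its origin, transversal to the discriminant. So $L$ is primitive on the generic fiber of $\cX$, and the level structure on $X$ induces one on $\cX\otimes\bC((t))$. The two arcs have the same monodromy and the same limit $y\in\oS(\bC)$. By Theorem~\ref{thm:AE}, they give the same limit of $R$ up to $\Aut^0(X_0)$. These limits depend only on a finite jet of the arc, so it does not matter that the second arc is formal.

As in Theorem~\ref{thm:period}, $L$ is primitive on all fibers over $Z^*$. By Abhyankar's lemma, every connected finite \'etale cover of $Z^*$ is given by a root of $t$. So the level structure extends over $Z^*$, and we get a morphism $Z^*\to M'\to S$.

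\begin{proposition}\label{prop:extends}
This morphism extends to $Z\to\oS_e$. It maps $\{t=0\}$ into a single stratum.
\end{proposition}

\begin{proof}
Blow up closed points to get $Z'\to Z$ with a morphism $f\colon Z'\to\oS$. Let $\Gamma\subset Z'$ be the preimage of $\{t=0\}$. It is connected, and it consists of the strict transform and of rational curves.

Let $N$ be the logarithm of the $\ell$-adic monodromy on $Z^*$. Take a closed point $w\in\Gamma$. Let $q_1,\dots,q_r$ be equations of the boundary divisors through $f(w)$. Their pullbacks vanish only along $\Gamma$. Computing the monodromy around a component $F$ of $\Gamma$ through $w$ in two ways, we get
\[
\ord_F(t)\,N=\textstyle\sum_j\ord_F(q_j)\,N_j .
\]
The $N_j$ are linearly independent. So $\ord_F(q_j)/\ord_F(t)$ is the same for all $F$ through $w$. It is positive for one of them, hence for all. Thus the generic point of each such $F$ maps to the same stratum as $w$.

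By connectedness, all of $\Gamma$ maps to the stratum containing $y$. That stratum has no complete rational curves. So $f$ contracts the exceptional curves and descends to $Z$. It lifts to $\oS_e$ because the orders of contact are divisible by $e$.
\end{proof}

\begin{corollary}\label{cor:cover}
Every point of the boundary of $\oS(k)$ is the image of the closed point of $Z$, for some admissible $y$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:extends}, an admissible point $y$ of a stratum $T$ lies in $T(\oO)$, and the closed point of $Z$ maps to its reduction. The map $T(\oO)\to T(k)$ is onto. So it suffices to see that all points of $T(\oO)$ are admissible. In Type II this is clear. In Type III, the admissible points and $T(\oO)$ are each a single orbit of the same group, and the first is contained in the second.
\end{proof}

\section{The rational curve divisor modulo $p$}\label{sec:rc}

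\subsection{Stable models}

Over $\bC$, the next statement is due to Shepherd-Barron \cite{SB}.

\begin{proposition}\label{prop:contract}
Let $R_k\subset X_k$ be a connected, nef, effective Cartier divisor with $R_k^2>0$, containing no stratum. Then $H^i(X_k,\cO(mR_k))=0$ for $i,m>0$, and $R_k$ is semiample. It is the pullback of a divisor $\oR_k$ on $\oX_k=\Proj\bigoplus H^0(mR_k)$, and $(\oX_k,\oR_k)$ is a stable pair in $\cP$.
\end{proposition}

\begin{proof}
We drop the index $k$ and put $R_i=R|_{V_i}$.

\emph{Vanishing.} We claim that $H^0(\cO_R)=k$. Since $R$ is connected, it suffices to show that a nilpotent function $u$ on $R$ is zero. The curve $R$ has no embedded points, so we may check this on each connected component of each $R_i$. Call these the pieces.

If $R_i^2>0$, then $R_i$ is numerically connected by the Hodge index theorem. So $H^0(\cO_{R_i})=k$ and $u|_{R_i}=0$. There is at least one such $i$.

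If $R_i\ne0$ and $R_i^2=0$, then $R_i$ meets $D_i$, since $R$ is connected. So $K_{V_i}\cdot R_i<0$, and $R_i$ is a sum of fibers of a ruling $g\colon V_i\to B$. A piece has the form $g^*(mb)$, and its ring of functions is $\cO_{B,b}/\mathfrak m_b^m$. A double curve $D'$ meeting this piece at a point $P$ is not contained in it, so $D'$ is flat over $B$. Hence this ring injects into $\cO_{R\cap D',P}$. So $u$ vanishes on the piece once it vanishes on an adjacent piece. The claim follows by connectedness.

Since $H^1(\cO_X)=0$, we get $H^1(\cO(-R))=0$. Serre duality gives $H^i(\cO(R))=0$ for $i>0$. The same argument applies to $mR$.

\emph{The contraction.} Over $\overline{\mathbb F}_p$, a nef line bundle on a projective curve is semiample. Sections of $\cO_R(mR)$ lift to $X$ by the vanishing. So $R$ is semiample and defines $f\colon X\to\oX$. The vanishing also gives $\mathbf Rf_*\cO_X=\cO_{\oX}$. By duality, $\oX$ is a Gorenstein surface with trivial dualizing sheaf.

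A fiber of $f$ is either disjoint from $R$ or contained in it. In the second case it has dimension at most $1$. Then all its thickenings have $H^1(\cO)=0$, and line bundles on them are determined by their degrees. So $\cO(R)$ is trivial near each fiber. Hence $R=f^*\oR$ for an ample Cartier divisor $\oR$.

The components of $\oX$ are the birational images of the $V_i$ with $R_i^2>0$. A generator of $\omega_{\oX}$ pulls back to a generator of $\omega_X$. So each normalized component, with its conductor, is crepant to $(V_i,D_i)$. In particular the conductor is reduced, and the Gorenstein surface $\oX$ is nodal in codimension $1$. Finally, $(V_i,D_i+\epsilon R_i)$ is log canonical because $R$ contains no stratum.
\end{proof}

\subsection{Limits of rational curves}

Let $O'$ be a divisorial valuation ring of the function field of $Z$, with residue field $\kappa$. We use two cases:
\begin{enumerate}
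\item[(a)] $O'$ is the local ring of the divisor $t=0$, so $\kappa=K$;
\item[(b)] $O'$ is the local ring of an exceptional curve over the closed point, so $\kappa\supset k$.
\end{enumerate}
Let $R_\kappa\subset\cX\otimes\kappa$ be the flat limit of $R$ over $O'$. Its geometric components are rational curves.

\begin{lemma}\label{lem:tree}
Suppose that $R_\kappa$ contains no stratum. Let $P$ be a geometric point of $R_\kappa$ on a double curve. In case (a), Type III, the coordinate $z(P)$ is a unit. In case (b), $P$ is defined over $k$.
\end{lemma}

\begin{proof}
Let $a(P)$ be the class of $P$ in $\bC^*/\oO^*$, in $\bar\kappa^*/k^*$, or in $E(\bar\kappa)/E(k)$, according to the case. These groups are torsion-free. We must show that $a(P)=0$.

After extending $O'$, the point $P$ lies in the image of a stable map $\varphi\colon T\to\cX\otimes\bar\kappa$ of genus $0$, which is the limit of the normalization of a component of $R$. Let $D$ be the double locus. Form a graph with a white vertex for each connected component of $T\setminus\varphi^{-1}(D)$, and a black vertex for each connected component of $\varphi^{-1}(D)$. The edges are the branches of $T$ joining them. This graph is a tree. Each black vertex maps to one point of $D$, which is not a triple point.

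A black vertex has valence at least $2$. Indeed, near its image the total space is $x_1x_2=t$. Suppose that all adjacent branches map to $x_1=0$. On the total space of the stable map, the function $x_2$ then vanishes on the black vertex and nowhere else nearby. This is impossible, because the black vertex is a point or a negative definite curve.

A white vertex defines a divisor on some $V_i$. It gives a relation
\[
\textstyle\sum\pm m_Q\,a(Q)=0,\qquad m_Q>0,
\]
with one term for each adjacent black vertex, where $Q$ is the image of that vertex. In Type III this is \eqref{eq:phi}, since $\phi_i$ takes values in $\oO^*$ in case (a) and in $k^*$ in case (b). On a rational component in Type II, it holds because all line bundles are defined over $k$. On an elliptic ruled component, a line bundle is defined over $k$ up to a pullback from $E$. We then take the difference of its restrictions to the two double curves.

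Consider the subgraph formed by the black vertices with $a\ne0$ and their neighbors. All its vertices have valence at least $2$. Since it lies in a finite tree, it is empty.
\end{proof}

The next lemma takes the place of arguments with differential forms, which fail for inseparable maps.

\begin{lemma}\label{lem:flow}
Let $(V,D)$ be a component of a Type III surface $X_O$ and $B=\Spec O$, or a component of $X_k$ and $B$ a smooth projective curve over $k$. Let $Y\to B$ be a regular proper model of $\bP^1$. Let $g\colon Y\to V$ be a morphism, over $O$ or $k$ respectively, which is generically finite onto its image, with $g(Y)\not\subset D$. Suppose that the images of the horizontal components of $g^{-1}(D)$ avoid the nodes of $D$. Then $g(Y)$ avoids the nodes of $D$.
\end{lemma}

\begin{proof}
We may blow up closed points of $Y$. The closed fibers of $Y\to B$ are trees of rational curves. At each node choose equations $x_1,x_2$ of the two branches of $D$, in the cyclic order. For two vertical curves $F,F'$ which meet over a node, put
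\[
\mu(F,F')=\ord_F(x_1)\ord_{F'}(x_2)-\ord_F(x_2)\ord_{F'}(x_1).
\]
Put $\mu(F,F')=0$ for all other pairs. We claim that $\sum_{F'}\mu(F,F')=0$ for each $F$. Note that near the preimage of a node the divisors of $x_1$ and $x_2$ are vertical.

If $F$ maps to a node, the numbers $\mu(F,F')$ are the orders of the zeros and poles of the rational function $x_2^{\ord_F x_1}/x_1^{\ord_Fx_2}$ on $F$. So their sum is zero.

Suppose that $F$ maps onto a component of $D_k$ with degree $\delta$, and has multiplicity $m$ in $g^*D$. Then the two nodes on that component contribute $m\delta$ and $-m\delta$. In the remaining cases all terms vanish.

So $\mu$ is a $1$-cycle on a union of trees. Hence $\mu=0$.

Now suppose that $g(Y)$ contains a node. At a point above it in the Stein factorization of $g$, the functions $x_1,x_2$ form a system of parameters. After blowing up, we find a curve $F$ over this point on which $x_2/x_1$ is a nonconstant function. Then $\ord_Fx_1=\ord_Fx_2>0$, and $\mu(F,F')\ne0$ at a zero of $x_2/x_1$. This is a contradiction.
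\end{proof}

\subsection{Recognizability}

Let $\cR\subset\cX$ be the closure of the divisor $R$ on the generic fiber. It is Cartier, since $\cX$ is regular.

\begin{theorem}\label{thm:rec}
The divisor $\cR$ is flat over $Z$. Its closed fiber is nef and contains no stratum of $X_k$. Its section algebra defines a morphism $Z\to\cP$, whose closed fiber is a stable pair.
\end{theorem}

\begin{proof}
By Section~\ref{sec:slice-period}, the restriction $R_K$ of $\cR$ to $X_K$ contains no stratum and is numerically equivalent to $L_R$. The bundles $\cO(\cR)$ and $L_R$ differ by a combination of the $V_i$. By \eqref{eq:sat}, they are isomorphic. So $\cR$ is the divisor of a section $s\in H^0(\cX,L_R)$, which is not divisible by any prime element of $O[[t]]$.

\emph{Step 1. The closure of $R_K$ in $X_O$ contains no stratum of $X_k$.} We may enlarge $K$ and treat each rational curve in $R_K$ separately. In Type II, its specialization consists of rational curves, so it does not contain $E$. In Type III, it meets the double locus at points with unit coordinates, by Lemma~\ref{lem:tree}. By Lemma~\ref{lem:flow} its closure avoids the triple points, so it contains no stratum.

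Thus on each component of $X_O$, the section $s$ is a constant times a section vanishing on no stratum. These constants have equal valuations, as one sees on the double curves. So $s|_{X_O}=c\,s_0$ with $c\in O$, where the divisor $R_k$ of $s_0$ on $X_k$ contains no stratum.

The divisor $R_k$ is nef by Proposition~\ref{prop:reduction}. It is connected, being a limit of connected curves. So Proposition~\ref{prop:contract} applies. In particular the modules $H^0(\cX,L_R^m)$ are free and commute with base change. It remains to show that $c$ is a unit.

\emph{Step 2. The constant $c$ is a unit.} Suppose not. Then the coordinates of $s$ generate a proper ideal, primary to the maximal ideal of $O[[t]]$. So the rational map $[s]$ from $Z$ to the relative linear system $|L_R|$ is undefined at the closed point. Resolve it by blowups.

The exceptional fiber is connected and is not contracted. It meets the strict transform of $\{t=0\}$ at a point mapping to $R_k$. Hence some exceptional curve maps onto a curve in $|L_R|$ through $R_k$. Let $O'$ be its local ring. Then $R_\kappa$ contains no stratum, and it is not defined over $k$.

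So $R_{\bar\kappa}$ contains a rational curve, on some component $(V,D)$ of $X_k$, which is not defined over $k$. Spreading it out gives a ruled surface $Y\to B$ over $k$ and a surjection $g\colon Y\to V$. By Lemma~\ref{lem:tree}, each horizontal component of $g^{-1}(D)$ is contracted to a smooth point of $D$. In Type III this contradicts Lemma~\ref{lem:flow}. In Type II it forces a vertical curve to dominate $E$. This is impossible, since vertical curves are rational.
\end{proof}

\section{Stable pair compactifications}\label{sec:slc}

\subsection{Extending a family from a surface}

The following lemma does not require $\cP$ to be separated or Deligne--Mumford. Its first step is a form of Grothendieck's local Lefschetz theorem \cite{SGA2}. Big Cohen--Macaulay algebras are used in a similar way in \cite{BdJ}.

\begin{lemma}\label{lem:hartogs}
Let $A$ be a complete regular local ring, flat over $W$, with residue field $k$. Let $Z=\Spec A/I$ be regular of dimension $2$, and let $Z^\circ$ be its punctured spectrum. Let $U\subset\Spec A$ be an open set containing $Z^\circ$, and let $f\colon U\to\cP$ be a morphism. Suppose that $f|_{Z^\circ}$ extends to $g\colon Z\to\cP$.

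Then, after shrinking $U$ around $Z^\circ$, the morphism $f$ extends to $\Spec A$, with the same closed fiber as $g$. The complement of $U$ has codimension at least $2$.
\end{lemma}

\begin{proof}
Every divisor in $\Spec A$ is principal, so it meets $Z^\circ$. This proves the last assertion.

We use the local structure of stacks with quasi-finite separated diagonal, see \cite{KM} and \cite[Sec.~2]{Con}. There is a representable, separated, \'etale morphism $\cW\to\cP$, whose image contains the closed fiber of $g$, such that $\cW$ has a finite flat cover by an affine scheme $V$ of finite type. The stack $\cW$ has finite diagonal. Its coarse space $Y$ is affine, and $V\to Y$ is finite. Since $Z$ is strictly henselian, $g$ lifts to $\cW$.

\emph{Step 1. Lifting $f$ to $\cW$.} The \'etale $U$-scheme $U\times_\cP\cW$ has a section over $Z^\circ$. Let $U'$ be the connected component containing it. By Zariski's main theorem, $U'$ is open in $\Spec A'$ for a domain $A'$ finite over $A$.

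The section extends uniquely to the punctured spectrum of each $A/I^m$. These rings have depth $2$. So we get a homomorphism of $A$-algebras
\[
A'\to\varprojlim A/I^m=A .
\]
Its kernel is a prime ideal over $0$, hence is zero. So $A'=A$, and $U'$ is an open subset of $U$. Replace $U$ by $U'$.

\emph{Step 2. Extending over a finite cover.} The composite $U\to\cW\to Y$ extends to $\Spec A$, because $Y$ is affine. On $Z$ it agrees with the map induced by $g$.

Lift the generic point of $U$ to $V$ over a finite extension of the function field. Let $T$ be the normalization of $A$ in that field. It is a local ring. Since $V\to Y$ is finite, the lift extends to $\Spec T\to V$. The induced map to $\cW$ agrees with $f$ over $U$, because $T$ is normal and $\cW$ has finite diagonal. It has the same closed fiber as $g$, because $\cW\to Y$ is bijective on points. Let $\bigoplus F_m$ be the section algebra of this family over $T$.

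\emph{Step 3. Descent.} By Andr\'e's theorem \cite[Sec.~0.7]{And}, there is a $T$-algebra $A^\sharp$ which is faithfully flat over $A$. Let $\cE$ be the section algebra of $f$, and put $E_m=\Gamma(U,\cE_m)$. By flat base change, $\Gamma(U_{A^\sharp},\cO)=A^\sharp$. Since $F_m$ is free, it follows that
\[
E_m\otimes_AA^\sharp=\Gamma(U_{A^\sharp},\cE_m\otimes A^\sharp)=F_m\otimes_TA^\sharp .
\]
This is compatible with products and with the section $s$. By faithful flatness, $\bigoplus E_m$ is a flat and finitely generated $A$-algebra. With its section, it defines a family in $\cP$ which has the required closed fiber.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The family is $\Proj\cE$ with the divisor of $s$, for $(\cE,s)$ as in Definition~\ref{def:E}. Over $\oS_{e,\bQ}\cup S$, all assertions were proved in Section~\ref{sec:rcdef}.

Let $x$ be a point of the boundary of $\oS(k)$. By Corollary~\ref{cor:cover}, there is a family $\cX\to Z$ whose period map $Z\to\oS_e$ sends the closed point to $x$. Lift this map to a smooth chart $P\to\oS_{e,W}$. Let $A$ be the completed local ring of $P\times_WZ$ at the closed point of the graph. Then $A$ is regular and flat over $\oS_e$, and the graph embeds $Z$ in $\Spec A$.

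Let $U\subset\Spec A$ be the preimage of $\oS_{e,\bQ}\cup(S\setminus\Theta)$. The pair $(\cE,s)$ defines $f\colon U\to\cP$. We check the hypotheses of Lemma~\ref{lem:hartogs}.

The only point of $Z^\circ$ of characteristic $p$ is $\Spec k((t))$. The K3 surface over it has infinite $\ell$-adic monodromy, so its geometric Picard rank is not $22$. By Lemma~\ref{lem:theta}, this point does not map to $\Theta$. Thus $Z^\circ\subset U$.

Theorem~\ref{thm:rec} gives $g\colon Z\to\cP$. It agrees with $f$ over $Z^*$ by construction. It agrees with $f$ at the generic point of $\{t=0\}$ by the uniqueness of stable limits in characteristic $0$.

So $f$ extends to $\Spec A$, and its closed fiber is a stable pair. The section algebra of the extension and the pullback of $\cE$ are degreewise reflexive, and they agree in codimension $1$. Hence they are equal. By flat descent, $(\cE,s)$ defines a family in $\cP$ over the local ring of $P$. This family spreads out to a neighborhood, where it agrees with $(\cE,s)$ by the same reflexivity argument.

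Thus $(\cE,s)$ defines a morphism $\oS_e\setminus\Theta\to\cP$, and its fibers over all $k$-points of the boundary are stable pairs. Being a stable pair is a constructible condition. So it holds at all points of the boundary.
\end{proof}

\subsection{The moduli stack}

Now let $p>5$. Log canonical inversion of adjunction holds for threefolds in these residue characteristics \cite[Cor.~10.1]{BMP}. As in \cite[Sec.~10]{BMP}, it implies that being slc is an open condition and that stable limits are unique. So the pairs in $\cP$ with $X$ Gorenstein, $K_X\equiv0$ and $(X,\epsilon R)$ slc form a separated open substack $\cP^{\rm slc}$.

\begin{definition}
Let $\oF^R_{2d}\subset\cP^{\rm slc}$ be the closure, with the reduced structure, of the locus of K3 surfaces of degree $2d$ in characteristic $0$ with their rational curve divisors.
\end{definition}

Its generic fiber is the compactification of \cite{AE}. Theorem~\ref{thm:main} gives a morphism $c$ from $\oS\setminus\Theta$ to its coarse space.

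Let $T$ be a Type III stratum, or the fiber of a Type II stratum over a $W$-point of the modular curve. It is a torsor under a torus or an abelian scheme $G$ over $W$. Over $\bC$, the normalization of the coarse space is semitoroidal. So $c|_{T_\bC}$ is the quotient by a connected subgroup $G'\subset G_\bC$, prescribed by the semifan, followed by a quasi-finite map.

\begin{theorem}\label{thm:moduli}
Let $p>5$ and $p\nmid d$.
\begin{enumerate}
\item The stack $\oF_{2d}^R$ is proper over $\bZ_{(p)}$ and has finite diagonal. It is the image of a blowup of $\oS_e$ centered in the supersingular locus.
\item The map $c|_{T_k}$ is the quotient by the reduction of $G'$, followed by a quasi-finite map.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Blow up the ideal generated by the coordinates of $s\in\cE_1$. It is supported on $\Theta$. After dividing $s$ by the equation of the exceptional divisor, we get a flat family of divisors. The new fibers are $ADE$ K3 surfaces with an ample divisor, so they are stable pairs. We get a morphism from a proper stack to the separated stack $\cP^{\rm slc}$. Its image is closed and proper, and so it equals $\oF^R_{2d}$. The diagonal is proper and quasi-finite, hence finite.

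(2) The group $G'$ extends to a torus or an abelian scheme mapping to $G$. The map $c$ is invariant under it, because this holds on the generic fiber and the target is separated.

For suitable $a$ and $b$, the line bundle $\cA=\det\pi_*\big(\omega^a(b\cR)\big)$ on $\oF^R_{2d}$ is ample on the coarse space in characteristic $0$ \cite{KP}. Pull back a power of it to the closure $\overline T$. It is nef on $\overline T_\bC$, and the associated contraction restricts on $T_\bC$ to the quotient by $G'$.

The same is true on $\overline T_k$ for the reduction of $G'$. For a toric variety, the polytope of $\cA$ is the same on both fibers. For an abelian scheme, nefness and the dimension of the kernel of $\phi_\cA\colon G\to G^\vee$ are the same on both fibers.

If a curve in $T_k$ is contracted by $c$, then $\cA$ has degree $0$ on its closure. So it lies in an orbit of the reduction of $G'$.
\end{proof}

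\section{Extensions}\label{sec:ext}

\subsection{Stable reduction}

The next statement holds in mixed and in equal characteristic.

\begin{corollary}\label{cor:reduction}
Let $(X,L)$ be a K3 surface with an ample line bundle of degree $2d$ over a discretely valued field of residue characteristic $p\nmid 2d$. After a finite extension, $X$ has a flat projective model on which a power of $L$ extends to an ample line bundle, and whose geometric closed fiber is a Gorenstein slc surface with trivial dualizing sheaf.
\end{corollary}

\begin{proof}
After a finite extension we may replace $L$ by a primitive class and choose a level structure. This gives a point of $S$. It extends to $\oS$ by properness, and to $\oS_e$ after we adjoin an $e$th root of a uniformizer. Pull back the family of Theorem~\ref{thm:main}.
\end{proof}

\subsection{K3 surfaces with automorphisms}

Let $G$ be a finite group. An action of $G$ on $(X,L)$ preserves the rational curve divisor. So in characteristic $0$ it defines a point of $\oF_{2d}^R$ with a $G$-action.

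\begin{corollary}
Let $p>5$ and $p\nmid d$. The stack of pairs in $\oF^R_{2d}$ with an action of $G$ is proper over $\bZ_{(p)}$.
\end{corollary}

\begin{proof}
It is closed in the $|G|$-fold fiber power of the inertia stack. The inertia stack is finite over $\oF_{2d}^R$ by Theorem~\ref{thm:moduli}.
\end{proof}

Taking closures in this stack, we get a stable pair compactification over $\bZ_{(p)}$ for each moduli space of K3 surfaces with a nonsymplectic automorphism and an invariant polarization of degree $2d$. There is no condition on the fixed locus, and $p$ may divide the order of the automorphism. The divisor here is the rational curve divisor. We make no claim about an integral model of the compactification in \cite{AEH}, which uses the fixed curve.

\end{document}
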